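\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\pr}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}

\title{TASEP fluctuations at the birth of a shock}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Burgers equation, exclusion process, shock formation, Gumbel law, Pearcey integral}

\begin{document}

\begin{abstract}
We study the totally asymmetric simple exclusion process started from a deterministic configuration with a smooth density profile on scale $N$. We determine its fluctuations at the points where the characteristics of Burgers' equation focus and a shock is born.

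The usual KPZ statistics fail there. The height exceeds its hydrodynamic value by order $N^{1/3}(\log N)^{2/3}$ and has Gumbel fluctuations of order $N^{1/3}(\log N)^{-1/3}$. We find the space-time scaling limit. It is a random solution of the inviscid Burgers equation with infinitely many merging shocks, and its mean is the Pearcey solution of the viscous equation. At a generic birth a second class particle fluctuates on the scale $N^{1/2}(\log N)^{-1/4}$. Afterwards its law is logistic for as long as the age of the shock is $o(N)$.

The proofs rest on a sharp Poisson approximation for the high points of the step solution.
\end{abstract}

\maketitle

\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) describes particles on $\Z$, no two of which share a site. Each particle tries to step to the right at rate 1, and succeeds if the site is free. Its height function $h(t,x)$ has $h(t,x+1)-h(t,x)$ equal to $1$ if $x$ is occupied at time $t$ and to $-1$ otherwise. A jump from $x-1$ to $x$ lowers $h(t,x)$ by 2.

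Fix $\eps>0$ and a density profile $\rho_0:\R\to[2\eps,1-2\eps]$ with a bounded continuous derivative. Put $\varphi(Y)=\int_0^Y(2\rho_0-1)$. Throughout, the initial configuration is deterministic, depends on a large parameter $N$, and satisfies
\begin{equation}\label{eqn:ID}
\sup_x\,|h(0,x)-N\varphi(x/N)|=o\big(N^{1/3}(\log N)^{-1/3}\big).
\end{equation}
Rounding the profile, for example, gives a bounded error. We omit the rounding of positions to integers. By the hydrodynamic limit \cite{R1,S}, $h(NT,NX)/N$ converges to
\begin{equation}\label{eqn:HL}
\Phi(T,X)=\max_Y\Psi_{T,X}(Y),\qquad \Psi_{T,X}(Y)=\varphi(Y)-\frac{(X-Y)^2}{2T}-\frac T2 .
\end{equation}
The density $\rho=(1+\partial_X\Phi)/2$ is the entropy solution of Burgers' equation
$$\partial_T\rho+\partial_X(\rho(1-\rho))=0,\qquad \rho(0,\cdot)=\rho_0 .$$

The maximizers in \eqref{eqn:HL} are the feet of the characteristics that reach $(T,X)$. Call a maximizer \emph{degenerate} if $\Psi_{T,X}''$ vanishes there. A point with one non-degenerate maximizer is a smooth point of the flow, and a point with several lies on a shock. In both situations there is a well developed Kardar-Parisi-Zhang (KPZ) theory, in which $h-N\Phi$ is of order $N^{1/3}$ and its law is built from Airy processes.

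This paper treats all the remaining points, those with a degenerate maximizer. We call them \emph{focal}. At a focal point neighbouring characteristics collide and the density gradient blows up. This is how a smooth profile creates a shock.

\subsection{Focal points}
The first result is that Tracy-Widom statistics give way to extreme value statistics.

\begin{thm}\label{thm:1}
Suppose $\rho_0$ is real analytic and $(T,X)$ is a focal point. There are explicit sequences $m_N\asymp N^{1/3}(\log N)^{2/3}$ and $c_N\asymp N^{1/3}(\log N)^{-1/3}$ such that for every $u\in\R$,
$$\lim_{N\to\infty}\pr{h(NT,NX)\le N\Phi(T,X)+m_N+c_Nu}=\exp\{-e^{-u}\}.$$
\end{thm}

\subsection{The law of the height for a general profile}
Theorem \ref{thm:1} comes from a formula that needs no assumption on the set of maximizers. For $|y|<t$ and $b>0$ define
\begin{equation}\label{eqn:lambda}
\lambda_t(y,b)=\frac{1}{4\pi\sqrt{2tb}}\,\exp\left\{-\frac{4\sqrt2}{3}\,\frac{b^{3/2}}{\sqrt t\,(1-y^2/t^2)}\right\}.
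\end{equation}
Given $(t,x)=(NT,NX)$, define the deficit of a starting point $y$ and the total intensity by
$$\Delta(y)=N\Phi(T,X)-N\Psi_{T,X}(y/N)\ge0,\qquad \Lambda_N(a)=\int_{x-t}^{x+t}\lambda_t\big(x-y,\,a+\Delta(y)\big)\,dy .$$

\begin{thm}\label{thm:2}
Let $T$, $X$ and $a$ depend on $N$, with $T$ in a compact subset of $(0,\infty)$ and $a/N^{1/3}\to\infty$. Then
$$\pr{h(NT,NX)\le N\Phi(T,X)+a}=\exp\{-\Lambda_N(a)\}+o(1).$$
At any fixed focal point, the solution $m_N$ of $\Lambda_N(m_N)=1$ satisfies $m_N/N^{1/3}\to\infty$, and
$$N^{-1/3}\big(h(NT,NX)-N\Phi(T,X)-m_N\big)\longrightarrow0\quad\text{in probability}.$$
\end{thm}

So at every focal point the correction to hydrodynamics is larger than the KPZ scale, while the fluctuations are smaller.

\subsection{Birth of the shock}
Call $(T_*,X_*)$ a \emph{birth point of order} $k\ge2$ if $\Psi=\Psi_{T_*,X_*}$ has a unique maximizer, which we place at $Y=0$, and
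$$\Psi(0)-\Psi(Y)=\gamma Y^{2k}+o(Y^{2k})\quad\text{with}\;\;\gamma>0 .$$
The generic case is $k=2$. For instance, suppose $\rho_0\in C^3$ and $\rho_0'$ has a unique positive maximum at $0$ with $\rho_0'''(0)<0$. Then the first singularity of Burgers' equation is a birth point of order 2, with $T_*=1/(2\rho_0'(0))$ and $\gamma=-\rho_0'''(0)/12$.

Let $v=1-2\rho_0(0)=X_*/T_*$, $\chi=(1-v^2)/4$ and $t_*=NT_*$. The KPZ height scale is $\sigma=2(\chi^2t_*)^{1/3}$. Set
\begin{equation}\label{eqn:scales}
\theta=\frac{\big(2(1-\frac1k)\log N\big)^{1/3}}{\sigma},\qquad L=\frac{N}{(\gamma\theta N)^{1/(2k)}},\qquad a_N=\sigma\Big(\frac34\log\frac{L}{8\pi\chi\theta t_*}\Big)^{2/3}.
\end{equation}
For $(\tau,\xi)\in\R^2$ define
\begin{equation}\label{eqn:window}
t=t_*+\frac{2t_*^2}{\theta L^2}\,\tau,\qquad x=vt+\frac{t_*}{\theta L}\,\xi,\qquad \HH_N(\tau,\xi)=\theta\,\big(h(t,x)+2\chi t+vx-a_N\big).
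\end{equation}
When $k=2$ this window has duration of order $N^{2/3}(\log N)^{-1/6}$ and width of order $N^{1/2}(\log N)^{-1/4}$.

A second class particle started at $y_0$ is the discrepancy between two TASEPs that use the same clocks and agree with the given initial configuration off $y_0$. Denote its position by $Q(t)$. The following is our main result.

\begin{thm}\label{thm:3}
Let $\Pi$ be a Poisson process on $\R^2$ with intensity $e^{-u}\,dq\,du$. At a birth point of order $k$, $\HH_N$ converges in law, uniformly on compact sets, to
\begin{equation}\label{eqn:limit}
\HH(\tau,\xi)=\max_{(q,u)\in\Pi}\,\big\{u-q^{2k}+\tau q^2+\xi q\big\}.
\end{equation}
All moments of $\HH_N(\tau,\xi)$ converge. In particular, with $\gamma_E$ denoting Euler's constant,
$$\E\,\HH_N(\tau,\xi)\longrightarrow\gamma_E+\log Z(\tau,\xi),\qquad Z(\tau,\xi)=\int_\R e^{-q^{2k}+\tau q^2+\xi q}\,dq .$$
For a second class particle started at $q_0L$, the process $\tau\mapsto\theta L\,(Q(t)-vt)/t_*$ converges in finite dimensional laws to the position $\mathcal Q(\tau)$ at which the slope of $\HH(\tau,\cdot)$ jumps over $q_0$. Its law is
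$$\pr{\mathcal Q(\tau)\le\xi}=\frac1{Z(\tau,\xi)}\int_{q_0}^\infty e^{-q^{2k}+\tau q^2+\xi q}\,dq .$$
\end{thm}

\paragraph{\textbf{How to read Theorem \ref{thm:3}}}
Only finitely many points of $\Pi$ matter on a compact set, so $\HH$ is convex and piecewise affine. Each piece solves the inviscid equation $\partial_\tau\HH=(\partial_\xi\HH)^2$. The rescaled density $\partial_\xi\HH$ is an increasing staircase with infinitely many steps, and the steps travel at their Rankine-Hugoniot speeds and merge. Thus the density has already broken into many small shocks before time $t_*$, and the macroscopic shock is assembled from them.

The mean behaves differently. Since $\partial_\tau Z=\partial_\xi^2Z$, the function $U=\E\,\HH$ solves the \emph{viscous} equation
$$\partial_\tau U=(\partial_\xi U)^2+\partial_\xi^2U .$$
For $k=2$, $Z$ is the real Pearcey integral, and $\partial_\xi U$ is the profile that Il'in \cite{Il} found at the formation of a viscous shock. In lattice units the viscosity is $1/(2\theta)=(\chi^2t_*/\log N)^{1/3}$. It arises entirely from averaging over the random positions of sharp shocks.

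\subsection{The young shock}
Suppose $\rho_0\in C^3$ and $k=2$. For $T$ slightly larger than $T_*$, Burgers' equation has exactly one shock near $X_*$. Denote its position by $X(T)$ and the densities on its two sides by $\rho_-(T)<\rho_+(T)$. The next theorem covers all times from the end of the window \eqref{eqn:window} until the shock has macroscopic age.

\begin{thm}\label{thm:4}
Let $T=T_N\to T_*$ with $(T-T_*)N^{1/3}(\log N)^{1/6}\to\infty$, and start a second class particle at the origin. For every $\xi\in\R$,
$$\lim_{N\to\infty}\pr{Q(NT)-NX(T)\le\frac{\sigma\,\xi}{2(\rho_+(T)-\rho_-(T))\,\big(3\log\frac1{T-T_*}\big)^{1/3}}}=\frac1{1+e^{-\xi}}.$$
\end{thm}

The limit is the difference of two independent Gumbel variables. By comparison, the position of a shock between two constant densities is a difference of two independent GOE Tracy-Widom variables \cite{FGN,QRa}.

\subsection{An overview of the argument}
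The height is the maximum over starting points $y$ of $N\Psi(y/N)$ plus a noise $W(y)$. The noise has size $N^{1/3}$ and correlation length $N^{2/3}$. At a generic birth point the deficit is of order $y^4/N^3$, which stays below $N^{1/3}$ for $|y|\le N^{5/6}$. Hence about $N^{1/6}$ nearly independent regions compete. The winner has a fluctuation of probability about $N^{-1/6}$, which convergence to the Airy process does not see.

We cut the line into short blocks. The events that $W$ is high in the various blocks are positively associated, so a Poisson approximation needs only their probabilities and pairwise covariances. Both are read from a determinantal formula. A last-visit decomposition removes the large triangular part of the kernel, and the remainder is bounded entrywise by a positive kernel of rank one. This proves Theorem \ref{thm:2}. For Theorem \ref{thm:3} we also show that $W$ hardly changes as $(t,x)$ moves through the window \eqref{eqn:window}.

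The argument uses the determinantal structure of TASEP. We expect the same limits for other models in the KPZ class but do not prove this.

\subsection{Review of the literature}
For random initial data, shock fluctuations are Gaussian of order $N^{1/2}$ and are inherited from time zero \cite{FF}; see \cite{R2} for general profiles. Deterministic shocks were studied by Ferrari and Nejjar \cite{FN1}, who found maxima of independent Tracy-Widom variables. Second class particles at such shocks are treated in \cite{FGN,BuF,FN3}.

The transition from smooth flow to a shock has been studied through the soft shock, an initial density jump of size $N^{-1/3}$ \cite{FN2,N}. Quastel and Rahman \cite{QRa}, whose paper is our starting point, proved that as this jump grows the height becomes the maximum of two lines with GOE Tracy-Widom intercepts. In those works the jump is put in at time zero. When the dynamics create it, the two lines are replaced by the Poisson family \eqref{eqn:limit}. As far as we know, the fluctuations at a focal point had not been determined for deterministic data.

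Curved data lead to the laws of $\max_y\{\A_2(y)-cy^2\}$, where $\A_2$ is the $\mathrm{Airy}_2$ process; see \cite{J2,CLW,QRe,MQR} for variational formulae of this kind. A focal point corresponds to $c=0$, where the maximum is infinite. That a Gumbel law should appear as $c\to0$ is the natural guess from extreme value theory, and we do not claim that guess as new. The leading order of the maximum of $\A_2$ over a long interval is found in \cite{BB}. Inward growing interfaces have been studied experimentally in \cite{FT}.

Poisson solutions of the inviscid equation go back to Kida's theory of Burgers turbulence \cite{K,MSW}, where the randomness is in the initial data. The Pearcey profile for deterministic viscous equations is studied in \cite{Il,DE,CG}. Our one-block estimate follows the pattern of Pickands \cite{P} for Gaussian processes, and expressing TASEP kernels through hitting problems for a geometric walk is an idea of \cite{MQR}.

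\section{The variational formula and the step kernel}\label{sec:tools}

Attach to each site a rate 1 Poisson process of marks. At a mark at $x$, the value $h(x)$ is replaced by $\max\{h(x-1),h(x+1)\}-1$. This rule commutes with maxima, which gives Sepp\"al\"ainen's envelope formula \cite{S} (see \cite{DZ} for the path form):
\begin{equation}\label{eqn:var}
h(t,x)=\max_{y\in\Z}\,\{h(0,y)-d(y,0;x,t)\}.
\end{equation}
Here $d(y,t_0;x,t)$ is the least number of steps of a nearest neighbour path that goes from $y$ at time $t_0$ to $x$ at time $t$ and meets no mark. It is at least $|x-y|$. It does not decrease when $t$ grows or marks are added, and
$$d(y,0;x,t)=\min_z\,\{d(y,0;z,t_0)+d(z,t_0;x,t)\}\quad\text{for}\;\;0<t_0<t .$$

Define the noise
$$W(y,t_0;x,t)=\frac{t-t_0}2+\frac{(x-y)^2}{2(t-t_0)}-d(y,t_0;x,t),\qquad W_t(y)=W(0,0;y,t).$$
Thus $W_t$ is the centred height of TASEP started from the step $-|y|$. Reversing time in the marks shows that, as processes in $y$,
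\begin{equation}\label{eqn:reverse}
W(y,0;x,t)\overset{law}{=}W_t(y-x).
\end{equation}

Distant starting points do not matter in \eqref{eqn:var}. If $(t,x)=(NT,NX)$ and $|x-y|>(1-\eps)t$, then
\begin{equation}\label{eqn:far}
\Delta(y)\ge4\eps^2t\quad\text{and}\quad h(0,y)-d(y,0;x,t)\le N\Phi(T,X)-4\eps^2t+o(N).
\end{equation}
Indeed, $|\varphi'|\le1-4\eps$. So $N\Psi$ drops by at least $9\eps^2t/2$ as $|x-y|$ goes from $(1-4\eps)t$ to $(1-\eps)t$, and it decreases further beyond that. Also, $N\varphi(y/N)-|x-y|$ decreases as $y$ moves away from $x$, and it equals $N\Psi+\eps^2t/2$ at distance $(1-\eps)t$.

For a second class particle started at $y_0$, let $h$ be the height with site $y_0$ empty. Let $h^-$ and $h^+$ be the maxima in \eqref{eqn:var} over $y\le y_0$ and $y>y_0$. Filling the site changes $\max\{h^-,h^+\}$ into $\max\{h^-,h^++2\}$, and the two heights differ exactly at the sites $x>Q(t)$. Since $h^\pm$ have the same parity,
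\begin{equation}\label{eqn:second}
Q(t)<x\iff h^+(t,x)\ge h^-(t,x).
\end{equation}

We use three known facts.

\paragraph{\textbf{Tail bound}}
There are $C,c>0$, depending on $\eps$, such that
\begin{equation}\label{eqn:tail}
\pr{|W_t(y)|>ut^{1/3}}\le Ce^{-cu}\quad\text{for}\;\;t\ge1,\;\;|y|\le(1-\eps)t,\;\;0\le u\le t^{1/3}.
\end{equation}
This follows from Johansson's identity between step TASEP and the Laguerre ensemble \cite{J1}, together with \cite[Theorem 2]{LR}.

\paragraph{\textbf{Association}}
If $E_1,\dots,E_m$ are decreasing events of the marks, then
\begin{equation}\label{eqn:assoc}
0\le\pr{\text{no $E_i$ occurs}}-\prod_i(1-\pr{E_i})\le\sum_{i<j}\Cov(E_i,E_j),
\end{equation}
where $\Cov$ is the covariance of the indicators. This inequality goes back to \cite{Le,New}. The lower bound is Harris' inequality. For the upper bound, $\sum_{i<j}\mathbf 1_{E_i}-\mathbf 1_{\cup_{i<j}E_i}$ is a decreasing function for each $j$. So $\Cov(\cup_{i<j}E_i,E_j)\le\sum_{i<j}\Cov(E_i,E_j)$, and one inducts on $j$.

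\paragraph{\textbf{The step kernel}}
In step TASEP let $J(n)$ be the number of jumps made by time $t$ by the particle that starts at $-n$. For integers $n\ge1$ and $j$,
\begin{equation}\label{eqn:dictionary}
J(n)<j\iff W_t(j-n)>\frac t2+\frac{(j-n)^2}{2t}-(n+j).
\end{equation}
For $a=(n,j)$ and $a'=(n',j')$ put $F_a(w)=(1-w)^nw^{-j}e^{tw}$ and
\begin{align}
K^\circ(a,a')&=\frac1{(2\pi\mathbf i)^2}\oint_0dw\oint_1dz\,\frac{F_a(w)}{F_{a'}(z)}\,\frac1{w(w-z)},\label{eqn:K0}\\
K(a,a')&=K^\circ(a,a')-\mathbf 1_{\{n<n'\}}\,\frac1{2\pi\mathbf i}\oint_0\frac{dw}{w}\,\frac{F_a(w)}{F_{a'}(w)}.\label{eqn:K}
\end{align}
The contours are small counterclockwise circles. For distinct labels $n_i$ and integers $j_i$,
\begin{equation}\label{eqn:det}
\pr{J(n_i)>j_i\;\text{for all}\;i}=\det(I-K)_{\{(n_i,j)\,:\;0\le j\le j_i\}}.
\end{equation}
This is the formula of \cite{BFPS,BF} for step initial data; see also \cite[Section 2]{MQR}. Negative $j$ have been dropped, since in those rows $K^\circ$ vanishes and $K$ is strictly triangular.

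A \emph{path} is a sequence of points $(n,j)$ in which $n$ increases by one at each step and $j$ does not increase. The single integral in \eqref{eqn:K} counts the paths from $a$ to $a'$. Call $\psi$ \emph{harmonic} if $\psi(n,j)=\sum_{j'\le j}\psi(n+1,j')$. For $0<|w|<1$ the function $a\mapsto F_a(w)$ is harmonic, and its reciprocal satisfies the adjoint equation
\begin{equation}\label{eqn:adjoint}
\sum_{j\ge j'}\frac1{F_{(n,j)}(w)}=\frac1{F_{(n+1,j')}(w)} .
\end{equation}

\section{Poisson approximation: proof of Theorem \ref{thm:2}}\label{sec:poisson}

The following proposition says that $\lambda_t(y,b)$ is the rate, per site, of the excursions of $W_t$ above level $b$.

\begin{prop}\label{prop:barrier}
Let $I_t\subset[-(1-\eps)t,(1-\eps)t]$ be a union of a bounded number of disjoint intervals. Let $b_t:I_t\to\R$ satisfy $t^{-1/3}\inf b_t\to\infty$. Suppose $b_t(y)-C_1y^2/t$ is concave on each of the intervals, for some fixed $C_1$. Then as $t\to\infty$,
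$$\pr{W_t(y)\le b_t(y)\;\text{for all}\;y\in I_t\cap\Z}=\exp\Big\{-\int_{I_t}\lambda_t(y,b_t(y))\,dy\Big\}+o(1).$$
\end{prop}

\subsection{Blocks}
Fix a function $s_*=s_*(t)\to\infty$. A \emph{block} consists of a centre $y$, a level $b=st^{1/3}$ and a length $\ell$ with
$$|y|\le(1-\eps)t,\qquad s_*\le s\le\log t,\qquad \ell\asymp t^{2/3}s^{-3/4}.$$
All estimates below are for large $t$ and are uniform over blocks. Put
$$\mu=\frac{1+y/t}2,\qquad\delta=\sqrt{\frac b{2t}},\qquad w_0=\mu-\delta,\qquad z_0=\mu+\delta .$$
Then
\begin{equation}\label{eqn:regime}
t\delta^3\asymp s^{3/2}\to\infty,\qquad\delta^2\ell\asymp s^{1/4}\to\infty,\qquad\delta\ell^2/t\asymp s^{-1}\to0,\qquad t\delta^4\to0,
\end{equation}
and
\begin{equation}\label{eqn:lambda2}
\lambda_t(y,b)=\frac1{8\pi t\delta}\exp\Big\{-\frac{4t\delta^3}{3\mu(1-\mu)}\Big\},\qquad-\partial_b\log\lambda_t(y,b)=\frac{\delta}{\mu(1-\mu)}+\frac1{2b}.
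\end{equation}
In particular, $\lambda_t$ changes by a factor $1+o(1)$ if $b$ moves by $o(1/\delta)$ or $y$ moves by $O(t^{2/3}\log t)$.

Let $n_0=t(1-w_0)(1-z_0)$ and $j_0=tw_0z_0$, and write $F_0=F_{(n_0,j_0)}$. Then $j_0-n_0=y$ and
\begin{equation}\label{eqn:saddle}
(\log F_0)'(w)=t\,\frac{(w-w_0)(z_0-w)}{w(1-w)} .
\end{equation}
Integrating gives
\begin{equation}\label{eqn:m0}
m_0:=\frac{F_0(w_0)}{F_0(z_0)}=(1+o(1))\,8\pi t\delta\,\lambda_t(y,b).
\end{equation}
Likewise, each of $F_0(w_0)/F_0(\mu)$ and $F_0(\mu)/F_0(z_0)$ equals $(1+o(1))\sqrt{m_0}$.

The \emph{labels} of the block are the integers $n$ with $|n-n_0|\le(1-\mu)\ell/2$. Set
$$\alpha=\frac{\log\frac{1-w_0}{1-z_0}}{\log\frac{z_0}{w_0}}=\frac\mu{1-\mu}+O(\delta^2),\qquad D(n,j)=j-j_0+\alpha(n-n_0).$$
Let $\Omega$ be the set of integer points $(n,j)$ with $n$ a label and $D(n,j)\le0$. The \emph{block event} $E$ is that $(n,J(n))\in\Omega$ for some $n$. It is a decreasing event of the marks.

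The right side of \eqref{eqn:dictionary} equals $b$ at $(n_0,j_0)$, and its gradient there is $-2(\mu,1-\mu)$. Along the boundary of $\Omega$ it therefore equals $b+O(1+\delta^2\ell+\ell^2/t)=b+o(1/\delta)$. Along this boundary $j-n$ moves in bounded steps across an interval of length $(1+o(1))\ell$ centred at $y$. As $W_t$ has bounded increments there, some $\eps_t\to0$ satisfies
\begin{equation}\label{eqn:sandwich}
\Big\{\max_{|y'-y|\le(1-\eps_t)\ell/2}W_t(y')>b+\frac{\eps_t}\delta\Big\}\subset E\subset\Big\{\max_{|y'-y|\le(1+\eps_t)\ell/2}W_t(y')>b-\frac{\eps_t}\delta\Big\}.
\end{equation}

When there are two blocks, their parameters carry the subscripts 1 and 2, and $w_i=\mu_i-\delta_i$, $z_i=\mu_i+\delta_i$.

\begin{lem}[Contour lemma]\label{lem:contour}
Consider two blocks, possibly equal. Let $2\ell_i/(\eps t)\le\eta_i\le\delta_i$, and put $r=\mu_1-\eta_1$ and $\zeta=\mu_2+\eta_2$. Let $a=(n,j)$, where $n$ is a label of the first block and $j\in\Z$, and let $a'=(n',j')\in\Omega_2$. The quantity
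$$\frac{C}{t\sqrt{\eta_1\eta_2}\,|\zeta-r|}\cdot\frac{F_a(r)}{F_{a'}(\zeta)}$$
bounds $|K^\circ(a,a')|$ if $r<\zeta$. It bounds $|K(a,a')|$ if $r-\zeta\ge\eta_1$ and $n<n'$.
\end{lem}

\begin{proof}
Use the circles $w=re^{\mathbf i\phi}$ and $z=1-(1-\zeta)e^{\mathbf i\phi'}$, with angles in $[-\pi,\pi]$. We have $|1-w|^2=(1-r)^2+2r(1-\cos\phi)$ and $n\le t(1-\mu_1)^2+\ell_1$. Hence
\begin{equation}\label{eqn:gauss1}
\frac{|F_a(w)|}{F_a(r)}\le\exp\Big\{-r(1-\cos\phi)\Big(t-\frac n{(1-r)^2}\Big)\Big\}\le e^{-ct\eta_1\phi^2}.
\end{equation}
Similarly $|z|^2=\zeta^2+2(1-\zeta)(1-\cos\phi')$ and $j'\le t\mu_2^2+\ell_2$, so
\begin{equation}\label{eqn:gauss2}
\frac{F_{a'}(\zeta)}{|F_{a'}(z)|}\le e^{-ct\eta_2\phi'^2}.
\end{equation}
If $r<\zeta$, these circles may be used in \eqref{eqn:K0} and $|w-z|\ge\zeta-r$ on them. This gives the first claim.

If $r>\zeta$, the circles cross at $\phi=\pm\phi_0$, where $\phi_0^2\asymp r-\zeta$. Enlarging the $z$-contour picks up the pole $z=w$ when $|\phi|<\phi_0$. Its contribution cancels the corresponding part of the single integral in \eqref{eqn:K}. So $K(a,a')$ is the double integral over the two circles minus the single integral over the arc $|\phi|\ge\phi_0$.

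The distance from $w$ to the $z$-circle is at least $c|\cos\phi-\cos\phi_0|\ge c'(|\phi|-\phi_0)^2$. For $|\phi|\le\phi_0/2$ this is of order at least $r-\zeta$, and that part of the double integral is bounded as before. For $|\phi|\ge\phi_0/2$, the bound \eqref{eqn:gauss1} is at most $\exp\{-ct^{1/5}\}$, because $r-\zeta\ge\eta_1\ge t^{-2/5}$. Also $\oint\oint|dw||dz|/|w-z|\le C$, since the inner integral is logarithmic in the distance. So this part is negligible.

On the arc, $|F_a(w)/F_{a'}(w)|$ is a constant multiple of $|1-w|^{n-n'}$, which is largest at $\phi=\pm\phi_0$. Those points lie on both circles. By \eqref{eqn:gauss1} and \eqref{eqn:gauss2} the arc contributes at most $\exp\{-ct^{1/5}\}F_a(r)/F_{a'}(\zeta)$, which is negligible too.
\end{proof}

\subsection{One block}
Let $a\in\Omega$. Define $G\psi(a)$ as the sum of $\psi(\text{end})$ over all paths that run from $a$ to the last label of the block and do not visit $\Omega$ after $a$. Let $V=K^\circ-K$ on $\Omega\times\Omega$. This is the strictly triangular kernel that counts paths. If $\psi$ is harmonic, then splitting paths at their last visit to $\Omega$ gives
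\begin{equation}\label{eqn:lastvisit}
\psi=(I+V)\,G\psi\quad\text{on}\;\;\Omega .
\end{equation}
The columns of $K^\circ$ are harmonic and vanish for $j<0$. So $I-K=(I+V)(I-GK^\circ)$ on the finite set $\Omega\cap\{j\ge0\}$, and \eqref{eqn:det} becomes
\begin{equation}\label{eqn:oneblock}
1-\pr E=\det(I-GK^\circ).
\end{equation}

For $r<\zeta$ in $[w_0,z_0]$ define
\begin{equation}\label{eqn:M}
M(r,\zeta)=\sum_{a\in\Omega}\frac{(GF(r))(a)}{F_a(\zeta)}=\sum_{\text{paths visiting}\;\Omega}\frac{F_{\rm end}(r)}{F_{\rm start}(\zeta)} .
\end{equation}
The paths in the second sum run from the first label to the last, and the equality follows from \eqref{eqn:adjoint}.

\begin{lem}\label{lem:walk}
If $\zeta-r\ge\delta$, then $M(r,\zeta)\le C\delta^{-1}e^{C\delta^2\ell}F_0(r)/F_0(\zeta)$. Moreover,
$$M(w_0,z_0)=(1+o(1))\,\frac{m_0\,\delta\ell}{1-\mu}.$$
For a large constant $R$, the paths on which $|D|$ somewhere exceeds $2R\delta\ell$ contribute a fraction $o(1)$ of $M(w_0,z_0)$.
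\end{lem}

\begin{proof}
A step that lowers $j$ by $g$ multiplies $F(r)$ by $(1-r)r^g$ and lowers $D$ by $g-\alpha$. Under $\mathbf P^r$ let the steps $g$ be independent with this geometric law. Let $S$ be the walk with increments $g-\alpha$, started at $0$ and run across the block, and let $S^*$ be its maximum. A path visits $\Omega$ if and only if $D(\text{start})\le S^*$.

Put $\vartheta=\log(\zeta/r)\asymp\delta$. For $a$ with a label in the block,
$$\frac{F_a(r)}{F_a(\zeta)}=\frac{F_0(r)}{F_0(\zeta)}\,e^{\vartheta D(a)+O(\delta^2\ell)}.$$
By the choice of $\alpha$, the error term is absent when $(r,\zeta)=(w_0,z_0)$. Summing over the starting point gives
\begin{equation}\label{eqn:Mwalk}
M(r,\zeta)=(1+O(\delta))\,e^{O(\delta^2\ell)}\,\frac{F_0(r)}{F_0(\zeta)}\,\frac{\E^re^{\vartheta S^*}}{\vartheta},
\end{equation}
with the same proviso. The increments of $S$ have mean $O(\delta)$ and exponential tails. Doob's inequality gives, for large fixed $R$,
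$$\E^re^{2\vartheta S^*}\le Ce^{C\delta^2\ell},\qquad\mathbf P^r\big[\max|S|>R\delta\ell\big]\le2e^{-cR^2\delta^2\ell}.$$
The first claim follows.

Now let $(r,\zeta)=(w_0,z_0)$. Then $e^{\vartheta S}$ is the likelihood ratio of $\mathbf P^{z_0}$ with respect to $\mathbf P^{w_0}$. The overshoot of $S$ above a level $u>0$ is at most one plus a geometric variable. Optional stopping therefore gives
$$\mathbf P^{z_0}[S^*\ge u]=(1+O(\delta))\,e^{\vartheta u}\,\mathbf P^{w_0}[S^*\ge u].$$
Integrating over $u$ yields $\E^{w_0}e^{\vartheta S^*}=1+(1+O(\delta))\,\vartheta\,\E^{z_0}S^*$. Under $\mathbf P^{z_0}$ the walk makes $(1-\mu)\ell+O(1)$ steps of mean $(1+o(1))\delta/(1-\mu)^2$. Its fluctuations are $O(\sqrt\ell)=o(\delta\ell)$. So $\E^{z_0}S^*=(1+o(1))\delta\ell/(1-\mu)$. Since $\delta^2\ell\to\infty$, the second claim follows from \eqref{eqn:Mwalk}.

A path that visits $\Omega$ and has $|D|>2R\delta\ell$ somewhere has either $D(\text{start})<-R\delta\ell$ or $\max|S|>R\delta\ell$. By Cauchy-Schwarz, such paths contribute at most
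$$Cm_0\delta^{-1}\big(e^{-cR\delta^2\ell}+e^{(C-cR^2)\delta^2\ell}\big).$$
This is negligible when $R$ is large.
\end{proof}

We will use a consequence of Hadamard's inequality. If a matrix satisfies $|A(a,a')|\le f(a)g(a')$ and $\sum_af(a)g(a)=\omega\le1$, then
\begin{equation}\label{eqn:hadamard}
|\mathrm{tr}\,A|\le\omega,\qquad|\det(I-A)-1+\mathrm{tr}\,A|\le\sum_{i\ge2}\frac{i^{i/2}\omega^i}{i!}\le C\omega^2 .
\end{equation}

\begin{lem}[Crossing lemma]\label{lem:crossing}
The block event $E$ and the event $\{\max_{|y'-y|\le\ell/2}W_t(y')>b\}$ both have probability $(1+o(1))\,\ell\,\lambda_t(y,b)$.
\end{lem}

\begin{proof}
By \eqref{eqn:lambda2} and \eqref{eqn:sandwich} it suffices to treat $E$. Write
$$K^\circ(a,a')=\kappa(a,a')\,\frac{F_a(w_0)}{F_{a'}(z_0)}.$$
Lemma \ref{lem:contour} with $\eta_1=\eta_2=\delta$ gives $|\kappa|\le C/(t\delta^2)$. We claim that
\begin{equation}\label{eqn:kappa}
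\kappa(a,a')=(1+o(1))\,\frac{1-\mu}{8\pi t\delta^2}\quad\text{if}\;\;|D(a)|,|D(a')|\le2R\delta\ell .
\end{equation}
By \eqref{eqn:gauss1} and \eqref{eqn:gauss2}, only angles of order $(t\delta)^{-1/2}=o(\delta)$ matter. For such angles, $F_a(w)/F_a(w_0)$ differs from $F_0(w)/F_0(w_0)$ by a factor $\exp\{O(\delta\ell|\phi|+\ell\phi^2)\}$, which tends to 1 by \eqref{eqn:regime}. The same holds in $z$.

By \eqref{eqn:saddle}, $(\log F_0)''$ equals $\pm(1+o(1))\,2t\delta/(\mu(1-\mu))$ at $w_0$ and $z_0$ respectively. The cubic terms are $O(t|\phi|^3)=o(1)$. The $w$-circle passes $w_0$ upwards and the $z$-circle passes $z_0$ downwards. So the two Gaussian integrals contribute $-\mu(1-\mu)/(4\pi t\delta)$, while $1/(w(w-z))$ contributes $-1/(2\mu\delta)$. This proves \eqref{eqn:kappa}.

The trace of $GK^\circ$ is the path sum \eqref{eqn:M} for $M(w_0,z_0)$, with each path weighted by $\kappa(\text{end},\text{last visit to }\Omega)$. Lemma \ref{lem:walk} and \eqref{eqn:m0} give
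$$\mathrm{tr}\,GK^\circ=(1+o(1))\,\frac{1-\mu}{8\pi t\delta^2}\cdot\frac{m_0\delta\ell}{1-\mu}=(1+o(1))\,\ell\lambda_t(y,b).$$
Finally, \eqref{eqn:hadamard} applies to $GK^\circ$ with $\omega=CM(w_0,z_0)/(t\delta^2)=O(\ell\lambda_t)$, which tends to zero. The lemma follows from \eqref{eqn:oneblock}.
\end{proof}

Subdividing an interval of length $t^{2/3}$ into blocks gives the following bound. If $B\subset[-(1-\eps)t,(1-\eps)t]$ is an interval of length at most $t^{2/3}$, $y\in B$, and $s_*\le s\le\log t$, then
\begin{equation}\label{eqn:cell}
\pr{\max_BW_t>st^{1/3}}\le Ct^{2/3}\lambda_t(y,st^{1/3})\le e^{-s^{3/2}}.
\end{equation}

\subsection{Two blocks}
Write $p_i=\ell_i\lambda_t(y_i,b_i)$.

\begin{lem}[Covariance lemma]\label{lem:cov}
There is a constant $C_2$ such that the following holds whenever $|y_1-y_2|\ge C_2\max\{\ell_1,\ell_2\}$.
\begin{enumerate}
\item If $|y_1-y_2|\ge6t\max\{\delta_1,\delta_2\}$, then $\Cov(E_1,E_2)\le Cp_1p_2\,t^2\delta_1\delta_2/|y_1-y_2|^2$.
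\item Otherwise, if $1/2\le b_1/b_2\le2$, then $\Cov(E_1,E_2)\le\sqrt{p_1p_2}\,\exp\{-cs_1^{1/4}\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $y_1>y_2$. For large $C_2$, every label of the first block is smaller than every label of the second. The off-diagonal parts $K_{12}$ and $K_{21}=K^\circ_{21}$ have columns that are harmonic within the block of their first argument. Applying \eqref{eqn:lastvisit} in each block gives $\pr{E_1^c\cap E_2^c}=\det(I-A)$, where
$$A_{11}=G_1K^\circ_{11},\qquad A_{22}=G_2K^\circ_{22},\qquad A_{12}=G_1K_{12},\qquad A_{21}=G_2K^\circ_{21}.$$
By \eqref{eqn:oneblock} and the Schur complement formula,
\begin{equation}\label{eqn:schur}
\Cov(E_1,E_2)\le\big|\det\big(I-(I-A_{22})^{-1}A_{21}(I-A_{11})^{-1}A_{12}\big)-1\big| .
\end{equation}

Put $g=\mu_1-\mu_2=(y_1-y_2)/(2t)$ and $\eta_i=\min\{\delta_i,g/3\}$. Let $r=\mu_1-\eta_1$ and $\zeta=\mu_2+\eta_2$, so that $r-\zeta\ge g/3$. Lemma \ref{lem:contour} gives
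\begin{align*}
|A_{12}(a,a')|&\le\kappa_{12}\,\frac{(G_1F(r))(a)}{F_{a'}(\zeta)},&\kappa_{12}&=\frac C{t\sqrt{\eta_1\eta_2}\,g},\\
|A_{21}(a,a')|&\le\kappa_{21}\,\frac{(G_2F(w_2))(a)}{F_{a'}(z_1)},&\kappa_{21}&=\frac C{t\sqrt{\delta_1\delta_2}\,(g+\delta_1+\delta_2)}.
\end{align*}
We saw that $|A_{ii}(a,a')|\le C(t\delta_i^2)^{-1}(G_iF(w_i))(a)/F_{a'}(z_i)$, and that this rank one kernel has trace $O(p_i)=o(1)$. Expanding the two inverses in \eqref{eqn:schur} in Neumann series therefore at most doubles the bound on $A_{21}$. Since covariances are at most 1, \eqref{eqn:hadamard} gives
\begin{equation}\label{eqn:covbound}
\Cov(E_1,E_2)\le C\,\kappa_{12}\,\kappa_{21}\,M_1(r,z_1)\,M_2(w_2,\zeta).
\end{equation}

In case (1), $r=w_1$ and $\zeta=z_2$. Lemma \ref{lem:walk} gives $M_i(w_i,z_i)\asymp t\delta_i^2p_i$, and the claim follows.

In case (2), $\delta_1\asymp\delta_2$, $\ell_1\asymp\ell_2$ and $\eta_1\asymp\eta_2\asymp g$. By \eqref{eqn:saddle}, in the first block $F_0(r)/F_0(\mu_1)\le\exp\{-ct\delta_1^2g\}$. Lemma \ref{lem:walk}, \eqref{eqn:m0} and the sentence following it then give
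$$M_1(r,z_1)\le C\delta_1^{-1}\exp\{C\delta_1^2\ell_1-ct\delta_1^2g\}\,\sqrt{p_1t\delta_1/\ell_1}.$$
The analogous bound holds for $M_2(w_2,\zeta)$. Since $2tg\ge C_2\ell_1$, the right side of \eqref{eqn:covbound} is at most
$$C\sqrt{p_1p_2}\;\frac t{(\delta_1\ell_1)^3}\,\exp\{(C-cC_2)\,\delta_1^2\ell_1\}.$$
Here $t/(\delta_1\ell_1)^3\asymp s_1^{3/4}$ and $\delta_1^2\ell_1\asymp s_1^{1/4}$. Taking $C_2$ large completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:barrier}}
Denote the integral in the proposition by $\Lambda$. We may assume that $\Lambda$ is bounded. Indeed, if $\Lambda\to\infty$ along a subsequence, we can intersect $I_t$ with a half-line to make the integral any prescribed constant. The bounded case then shows that the probability tends to 0.

Use the coordinate $q=y/t^{2/3}$ and put $s(q)=b_t(y)/t^{1/3}$. Then $s(q)-C_1q^2$ is concave on each interval. Choose $s_*\to\infty$ with $s_*\le\inf s-1$ and $s_*\le\sqrt{\log t}$. A \emph{cell} is an interval $[i,i+1]$, $i\in\Z$, that meets the domain of $s$. Its \emph{level} $s_i$ is the infimum of $s$ over it. By \eqref{eqn:cell}, the probability of crossing the barrier in a cell and the contribution of the cell to $\Lambda$ are both $O(\pi_i)$. Here
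$$\pi_i=t^{2/3}\lambda_t\big(y_i,\,t^{1/3}\min\{s_i,\log t\}\big),$$
and $y_i$ is any point of $I_t$ in the cell.

\emph{Step 1: discarding cells.} We discard three kinds of cells in turn. For each kind, $\sum\pi_i=o(1)$.

(i) Cells with $s_i>\frac12\log t$. There are $O(t^{1/3})$ of them, and for each $\pi_i$ is smaller than any power of $t$.

(ii) Cells within distance $s_i+2$ of an endpoint of one of the intervals. If the $m$-th cell from an endpoint is of this kind, its level is at least $\max\{s_*,m-4\}$. The bounds in \eqref{eqn:cell} then sum to $o(1)$.

(iii) Cells within distance $s_i$ of a point $q'$ with $s(q')\le s_i-1$. By the concavity assumption, $s\le s_i-1/2$ on an interval of fixed length on one side of $q'$. By \eqref{eqn:lambda2}, $\pi_i$ is at most $Ce^{-c\sqrt{s_i}}$ times the contribution to $\Lambda$ of the $(s_i+1)$-neighbourhood of the cell. A point lies in $O(m)$ such neighbourhoods with $s_i\in[m,m+1)$. So
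$$\sum\pi_i\le C\Lambda\sum_{m\ge s_*}me^{-c\sqrt m}=o(1).$$

On the $s_i$-neighbourhood of a remaining cell, $s\ge s_i-1$ and $s-C_1q^2$ is concave. Also $s$ takes the value $s_i$ in the cell. Hence $s$ is Lipschitz on the cell, with a constant that depends only on $C_1$.

\emph{Step 2: passing to blocks.} Split each remaining cell into $\lceil s_i^{3/4}\rceil$ equal intervals $B$. On any bounded number of consecutive intervals, $s$ varies by $O(s_i^{-3/4})$, and so $b_t$ varies by $o(1/\delta)$. Let $p_B$ be the contribution of $B$ to $\Lambda$. Then $\max p_B\to0$ and $\sum p_B=\Lambda+o(1)$.

By Lemma \ref{lem:crossing}, a crossing in $B$ has probability $(1+o(1))p_B$. The lower bound in \eqref{eqn:assoc} shows that no crossing occurs with probability at least $e^{-\Lambda}-o(1)$. By \eqref{eqn:sandwich}, the crossing event in $B$ contains a block event $E_B$ that also has probability $(1+o(1))p_B$. By the upper bound in \eqref{eqn:assoc}, it remains to show that
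$$\sum_{B\ne B'}\Cov(E_B,E_{B'})=o(1).$$

\emph{Step 3: summing covariances.} Let $B$ and $B'$ lie in cells of levels $s$ and $s'$. Suppose first that their distance in the $q$ coordinate is at least $\frac12\max\{s,s'\}$. Then Lemma \ref{lem:cov}(1) bounds the covariance by $Cp_Bp_{B'}/s_*$. These pairs contribute $O(\Lambda^2/s_*)$.

For all other pairs $|s-s'|\le1$, by rule (iii), and each $B$ has $O(s^2)$ such partners. Since $p_{B'}\le e^{-cs^{3/2}}$, both parts of Lemma \ref{lem:cov} give
$$\Cov(E_B,E_{B'})\le(p_B+p_{B'})\,e^{-cs^{1/4}}$$
whenever the lemma applies. These pairs contribute $o(\Lambda)$.

For each $B$ there remain boundedly many partners $B'$, at most a bounded number of intervals away. Consider the run of consecutive intervals from $B$ to $B'$, and let $b$ be the minimum of $b_t$ on it. For $B''$ in the run, let $\tilde E_{B''}=\{\max_{B''}W_t>b\}\supset E_{B''}$. Lemma \ref{lem:crossing} applies to each interval and also to the whole run, and its estimate is linear in the length. Therefore
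$$\pr{E_B\cap E_{B'}}\le\sum_{B''}\pr{\tilde E_{B''}}-\pr{\cup_{B''}\tilde E_{B''}}=o(p_B).$$
These pairs contribute $o(\Lambda)$ as well. \qed

\subsection{Proof of Theorem \ref{thm:2}}
By \eqref{eqn:far}, only $|x-y|\le(1-\eps)t$ matters in \eqref{eqn:var} and in $\Lambda_N$. The event in the theorem says that for all such $y$,
$$W(y,0;x,t)\le a+\Delta(y)+N\varphi(y/N)-h(0,y).$$
We have $\Delta''=1/t-\varphi''/N\le C/t$. So by \eqref{eqn:reverse}, Proposition \ref{prop:barrier} applies to the two barriers $a+\Delta\pm\omega_N$, where $\omega_N$ is the error in \eqref{eqn:ID}.

Fix a large constant $C$. Levels above $CN^{1/3}(\log N)^{2/3}$ contribute $o(1)$ to the integral. At lower levels, a shift by $\omega_N$ changes $\lambda_t$ by a factor $1+o(1)$. This proves the formula.

Now let $Y$ be a degenerate maximizer at a fixed point $(T,X)$. Then $\Delta(NY+qN^{2/3})=o(N^{1/3})$ locally uniformly in $q$. So $\Lambda_N(uN^{1/3})\to\infty$ for each fixed $u>0$, and hence $m_N/N^{1/3}\to\infty$. By \eqref{eqn:lambda2}, $-(\log\Lambda_N)'(a)\ge4\sqrt{a/(2t)}$. Thus $\Lambda_N(m_N+uN^{1/3})$ tends to 0 for $u>0$ and to $\infty$ for $u<0$. The last claim follows. \qed

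\section{Shock formation: proofs of Theorems \ref{thm:1}, \ref{thm:3} and \ref{thm:4}}\label{sec:birth}

We first record the meaning of the scales \eqref{eqn:scales}. One has
\begin{equation}\label{eqn:aN}
\frac43\Big(\frac{a_N}\sigma\Big)^{3/2}=\log\frac L{8\pi\chi\theta t_*}=\frac{k-1}{3k}\log N-\frac{2k+1}{6k}\log\log N+\text{const}.
\end{equation}
At position $x_*=vt_*$ and level $a_N$, the exponent in \eqref{eqn:lambda2} is minus the left side of \eqref{eqn:aN}, and $\delta/\chi=(1+o(1))\theta$. Moving the position by $L\log^2N\le N^{1-c}$ changes the exponent by a relative amount $O(N^{-c})$. Hence, uniformly over $|q|\le\log^2N$,
\begin{equation}\label{eqn:local}
L\,\lambda_{t_*}\big(x_*-Lq,\;a_N+u/\theta\big)\;\;
\begin{cases}
\to e^{-u}&\text{locally uniformly in }u,\\
\le Ce^{-u/2}&\text{for }u\ge0,\\
\ge ce^{|u|/2}&\text{for }-\theta a_N/2\le u\le0 .
\end{cases}
\end{equation}
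At a birth point the deficit satisfies
\begin{equation}\label{eqn:deficit}
\theta\Delta(Lq)\to q^{2k}\;\;\text{locally uniformly},\qquad\theta\Delta(Lq)\ge cq^{2k}\;\;\text{for}\;\;|Lq|\le3t_* .
\end{equation}

\subsection{Proof of Theorem \ref{thm:1}}
The function $\Psi_{T,X}$ is analytic and tends to $-\infty$. So it has finitely many maximizers $Y_i$, at which the deficit vanishes to finite orders $2k_i$. For those with $k_i\ge2$, define $\sigma_i$, $\theta_i$, $L_i$ and $a_{N,i}$ as in \eqref{eqn:scales}, with the origin moved to $Y_i$. Let $\Lambda_{N,i}$ be the part of $\Lambda_N$ coming from $|y-NY_i|\le L_i\log^2N$. By \eqref{eqn:local}, \eqref{eqn:deficit} on this range, and dominated convergence,
$$\Lambda_{N,i}(a_{N,i}+u/\theta_i)\longrightarrow e^{-u}\int_\R e^{-q^{2k_i}}\,dq .$$

When $a\asymp N^{1/3}(\log N)^{2/3}$, the rest of $\Lambda_N(a)$ is $o(1)$. Indeed, the points within $N^{2/3}\log N$ of a non-degenerate maximizer contribute $O(N^{-c})$. At all other points $\Delta\ge cN^{1/3}\log^2N$.

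The ratio $(2k+1)/(k-1)$ determines $k$. So \eqref{eqn:aN} shows that $\theta_i(a_{N,i}-a_{N,j})$ tends to $+\infty$ or $-\infty$, unless $k_i=k_j$ and $\sigma_i=\sigma_j$. In the latter case $\theta_i=\theta_j$ and the sequence has a finite limit. Choose $i$ for which none of these limits is $-\infty$. Then $\Lambda_N(a_{N,i}+u/\theta_i)\to C_*e^{-u}$ for a constant $C_*>0$. Theorem \ref{thm:2} gives the result with $c_N=1/\theta_i$ and $m_N=a_{N,i}+c_N\log C_*$. \qed

\subsection{Proof of Theorem \ref{thm:3}}
Let $(\tau,\xi)$ range over a fixed compact set, and let $(t,x)$ be given by \eqref{eqn:window}. Then $|t-t_*|\le N^{2/3}$ and $|x-vt|\le N^{1/2}$ for large $N$. Call an event \emph{overwhelming} if it fails with probability $O(N^{-m})$ for every $m$.

\begin{lem}[Freezing lemma]\label{lem:freeze}
On an overwhelming event, for all such $(t,x)$ and all $|y|\le L\log^2N$,
$$|W(y,0;x,t)-W(y,0;x_*,t_*)|\le N^{0.31}.$$
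\end{lem}

\begin{proof}
Since $d$ is monotone in $t$, we may assume $t\in t_*+\Z$ at the cost of a bounded error. Put $t_0=t_*-N^{0.9}$. Consider all legs from time $0$ to $t$, from $0$ to $t_0$, and from $t_0$ to $t$, that have speed at most $1-\eps$ and endpoints within $4t_*$ of the origin. By \eqref{eqn:tail} and a union bound, on an overwhelming event all of them satisfy
\begin{equation}\label{eqn:good}
|W|\le(\text{duration})^{1/3}\log^2N .
\end{equation}

Let $u=(x-y)/t$, so that $|u|\le1-3\eps$, and let $\bar z=y+ut_0$. For a leg with displacement $x'$ and duration $t'$, define its excess as
$$d-ux'-\frac{(1-u^2)t'}2=\frac{(x'-ut')^2}{2t'}-W .$$
If $|x'|>(1-\eps)t'$, the excess is at least $\eps^2t'$ because $d\ge|x'|$. The composition rule for $d$ says that $-W(y,0;x,t)$ is the least total excess of two legs that meet at time $t_0$. That is,
\begin{equation}\label{eqn:compose}
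W(y,0;x,t)=\max_z\Big\{W(y,0;z,t_0)+W(z,t_0;x,t)-(z-\bar z)^2\Big(\frac1{2t_0}+\frac1{2(t-t_0)}\Big)\Big\}.
\end{equation}
By \eqref{eqn:good}, the optimal total excess is $O(N^{1/3}\log^2N)$, and no leg has excess below $-CN^{1/3}\log^2N$. So both optimal legs have speed at most $1-\eps$, and the optimal $z$ satisfies $|z-\bar z|\le N^{0.62}$.

Let $\bar z_*$ be the value of $\bar z$ for $(t_*,x_*)$. Then
$$|\bar z-\bar z_*|\le C\big(1+|x-vt|+|y||t-t_*|/N\big)\le N^{0.51}.$$
So for both endpoints, the maximum in \eqref{eqn:compose} may be taken over $|z-\bar z_*|\le2N^{0.62}$. On this set the first term is the same for both. The second term is $O(N^{0.3}\log^2N)$ by \eqref{eqn:good}. The quadratic terms differ by $O(N^{0.62+0.51-0.9}+N^{1.24+2/3-1.8})=O(N^{0.23})$.
\end{proof}

\emph{Convergence in law.} Let $I$ be $\R$ or a half-line. Define $\HH_N^I$ like $\HH_N$, but with the maximum in \eqref{eqn:var} restricted to $y\in LI$. Define $\HH^I$ by restricting \eqref{eqn:limit} to $q\in I$.

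Let $\Delta$ be the deficit at the birth point. Then $N\varphi(y/N)=-vy+y^2/(2t_*)-\Delta(y)$, and so
$$N\varphi(y/N)-\frac t2-\frac{(x-y)^2}{2t}+2\chi t+vx=-\Delta(y)+\frac{(t-t_*)y^2}{2tt_*}+\frac{(x-vt)y}t-\frac{(x-vt)^2}{2t}.$$
For $y=Lq$, the right side multiplied by $\theta$ is
$$-\theta\Delta(Lq)+\frac{t_*}t\,(\tau q^2+\xi q)+o(1).$$
By \eqref{eqn:far}, \eqref{eqn:deficit} and \eqref{eqn:good}, on an overwhelming event the points with $|q|>\log^2N$ do not attain the maximum. Since $\theta N^{0.31}\to0$, Lemma \ref{lem:freeze} and \eqref{eqn:ID} give $\HH_N^I=\tilde\HH_N^I+o(1)$ on an overwhelming event, uniformly on compact sets. Here
$$\tilde\HH_N^I(\tau,\xi)=\max_{q\in I,\;|q|\le\log^2N,\;Lq\in\Z}\Big\{\theta\big(W(Lq,0;x_*,t_*)-a_N-\Delta(Lq)\big)+\tau q^2+\xi q\Big\}.$$

Take finitely many $(I_i,\tau_i,\xi_i,u_i)$. The event that $\tilde\HH_N^{I_i}(\tau_i,\xi_i)\le u_i$ for all $i$ says that $W(\cdot,0;x_*,t_*)$ stays below the barrier
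$$a_N+\Delta(Lq)+\frac{f(q)}\theta,\qquad f(q)=\min_{i\,:\;q\in I_i}\,(u_i-\tau_iq^2-\xi_iq).$$
This barrier satisfies the hypotheses of Proposition \ref{prop:barrier}, because $\theta L^2\ge t_*$ for large $N$ and a minimum of concave functions is concave. By \eqref{eqn:local}, \eqref{eqn:deficit} and dominated convergence, the probability of the event tends to
$$\exp\Big\{-\int e^{-q^{2k}-f(q)}\,dq\Big\}=\pr{\HH^{I_i}(\tau_i,\xi_i)\le u_i\;\text{for all}\;i}.$$
This proves joint convergence of the finite dimensional laws. The functions $\tilde\HH_N^{\R}$ are convex in $(\tau,\xi)$, so tightness of their values implies tightness of their local Lipschitz constants. Convergence is therefore uniform on compact sets.

\emph{The second class particle.} Take $I_-=(-\infty,q_0]$ and $I_+=(q_0,\infty)$. The function $\HH^{I_+}-\HH^{I_-}$ increases strictly in $\xi$ from $-\infty$ to $\infty$, and it vanishes at $\xi=\mathcal Q(\tau)$. For fixed $(\tau,\xi)$, the variables $\exp\{-\HH^{I_\pm}\}$ are independent exponentials with rates $\int_{I_\pm}e^{-q^{2k}+\tau q^2+\xi q}dq$. In particular they are almost surely distinct. The convergence and the formula for the law of $\mathcal Q$ now follow from \eqref{eqn:second}.

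\emph{Moments.} Fix $(\tau,\xi)$ and write $\tilde\HH=\tilde\HH_N^\R(\tau,\xi)$. The difference $h(0,x)-h(t,x)$ is at most twice a Poisson variable of mean $t$, so the complement of an overwhelming event contributes $o(1)$ to every moment. On an overwhelming event, $\HH_N=\tilde\HH+o(1)$ and $|\tilde\HH|\le\log^3N$. Since $\theta a_N\asymp\log N$, it suffices to prove
\begin{equation}\label{eqn:UI}
\pr{|\tilde\HH|>u}\le Ce^{-u/2}\quad\text{for}\;\;0\le u\le\theta a_N/2 .
\end{equation}

If $\tilde\HH>u$, then $W$ somewhere exceeds $a_N+(u+cq^{2k}-C)/\theta$. Sum \eqref{eqn:cell} over intervals of length $t_*^{2/3}$, capping the level at $t_*^{1/3}\log t_*$, and use \eqref{eqn:local}. This gives the upper tail.

If $\tilde\HH<-u-C$, then $W\le a_N-u/\theta$ on $|y|\le L$. Cover this interval by blocks whose events are contained in the corresponding crossing events, as in Step 2 of the proof of Proposition \ref{prop:barrier}. Let $\mathcal N$ be the number of these block events that occur. By Lemma \ref{lem:crossing} and \eqref{eqn:local}, $\E\,\mathcal N\ge ce^{u/2}$.

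The block probabilities are comparable to one another and at most $N^{-c}$, and $t\delta/\ell\asymp s^{5/4}$ with $s\asymp(\log N)^{2/3}$. So Lemma \ref{lem:cov}, with the trivial bound for the boundedly many nearest blocks, gives $\mathrm{Var}\,\mathcal N\le C\,\E\,\mathcal N$. Chebyshev's inequality yields $\pr{\mathcal N=0}\le Ce^{-u/2}$. This proves \eqref{eqn:UI}.

Finally, $\HH(\tau,\xi)-\log Z(\tau,\xi)$ is a standard Gumbel variable, whose mean is $\gamma_E$. \qed

\subsection{Proof of Theorem \ref{thm:4}}
Let $\beta=1/T_*-1/T$ and $\Psi=\Psi_{T,X(T)}$, and let $Y_-<0<Y_+$ be the two maximizers. Then
$$2(\rho_+-\rho_-)=\frac{Y_+-Y_-}T,\qquad\Psi''(Y)=\beta-(12\gamma+o(1))Y^2\;\;\text{as}\;\;Y\to0 .$$
The integral of $\Psi''$ over $[Y_-,Y_+]$ vanishes, so $Y_\pm=O(\sqrt\beta)$. Up to an affine function, $\beta^{-2}\Psi(\sqrt\beta\,r)$ converges locally in $C^2$ to $r^2/2-\gamma r^4$. This quartic has a unique double tangent. Consequently
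$$Y_\pm=\pm(1+o(1))\sqrt{\beta/(4\gamma)},\qquad\Psi''(Y_\pm)=-(2+o(1))\beta .$$

In this proof, redefine
$$\theta=\sigma^{-1}\big(3\log\tfrac1\beta\big)^{1/3},\qquad L=\sqrt{N/(\theta\beta)} .$$
The hypothesis on $T$ gives $\theta N\beta^2\to\infty$, that is, $L=o(N\sqrt\beta)$. Let $t=NT$, and let $\Delta$ be the deficit at $(T,X(T))$. On each half-line $\pm y\ge0$ write $y=NY_\pm+Lq$. Then $\theta\Delta(y)\to q^2$ locally uniformly in $q$, and $\theta\Delta(y)\ge cq^2$ for $|y|\le3t$. The lower bound follows from the $C^2$ convergence when $|y|/N\le C\sqrt\beta$. It follows from $\Psi''\le-\beta$ in the rest of a fixed neighbourhood of the origin, and from uniqueness of the maximizer at time $T_*$ beyond that.

Define $a$ by $L\lambda_t(vt,a)=1$. Since $L/t^{2/3}=\beta^{-1/2+o(1)}$,
$$\frac43\Big(\frac a\sigma\Big)^{3/2}=\Big(\frac12+o(1)\Big)\log\frac1\beta .$$
So $a/N^{1/3}\to\infty$, and $\delta/\chi=(1+o(1))\theta$ at level $a$.

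Now let $x=NX(T)+z$, with $z=\xi/(2\theta(\rho_+-\rho_-))$. Moving the endpoint by $z$ adds $zy/t$ and a constant to $N\Psi(y/N)$. On the two half-lines,
$$\frac{\theta zy}t=\frac{\xi\,y/N}{Y_+-Y_-}=\pm\frac\xi2+o(1+|q|).$$
So there is a deterministic $C_N$ for which the event $\{h^\pm(t,x)\le C_N+u_\pm/\theta\text{ for both signs}\}$ is a barrier event for $W(\cdot,0;x,t)$. Up to $o(1/\theta)$, the barrier is $a+u_\pm/\theta+\Delta(y)-zy/t$.

The direction $(x-y)/t$ equals $v+O(\sqrt\beta\,(1+|q|))$. At level $a$ this changes the exponent in \eqref{eqn:lambda} by $O\big(\sqrt\beta\log(1/\beta)(1+|q|)\big)=o(1+|q|)$. Hence $L\lambda_t$, evaluated on the barrier, converges to $e^{-u_\pm-q^2\pm\xi/2}$. By \eqref{eqn:lambda2} it is at most $Ce^{-cq^2}$. Proposition \ref{prop:barrier} and \eqref{eqn:far} show that the probability of the event tends to
$$\exp\big\{-\sqrt\pi\,e^{-u_++\xi/2}-\sqrt\pi\,e^{-u_--\xi/2}\big\}.$$
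Thus $\theta(h^+-h^-)$ converges in law to $\xi$ plus the difference of two independent standard Gumbel variables. By \eqref{eqn:second}, $\pr{Q(t)<x}\to1/(1+e^{-\xi})$. Since $\log\beta=(1+o(1))\log(T-T_*)$ and the limit is continuous in $\xi$, this proves the theorem. \qed

\end{document}
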